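\documentclass[leqno,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bD}{\mathbf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title{Genus one Gopakumar--Vafa integrality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

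\begin{document}
\maketitle

\begin{abstract}
Klemm, Pandharipande, and Zinger expect the genus one Gromov--Witten series of a Calabi--Yau manifold to be an integral combination of two universal series. One belongs to elliptic curves. The other belongs to families of rational curves and has denominator $24$. We show that such an expansion exists for closed symplectic Calabi--Yau manifolds of every dimension. The proof works with clusters of cycles, and perturbs the Cauchy--Riemann equation by terms which depend on the cycle underlying the solution.
\end{abstract}

\tableofcontents

\section{Introduction}

The Gopakumar--Vafa formula \cite{GV} expresses the Gromov--Witten invariants of a Calabi--Yau threefold in terms of integers. Klemm and Pandharipande \cite{KP} and Pandharipande and Zinger \cite{PZ} proposed analogues in higher dimensions. Let $(X,\omega)$ be a closed symplectic $2n$--manifold which is \textbf{Calabi--Yau}, meaning that $c_1(X,\omega)$ vanishes on $H_2(X,\Z)$. If $n\geq4$, then the invariants of genus at least two vanish for dimension reasons. Integrality in genus zero was established by Ionel and Parker \cite[\S9]{IP}. This leaves the genus one invariants $\GW_A\in\Q$, for $A\in H_2(X,\Z)$ with $\omega(A)>0$. The proposed formula is
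\begin{equation}\label{Eq_PZ}
 \sum_A \GW_A\,q^A
 =\sum_A n_A\sum_{d=1}^\infty\frac{\sigma(d)}{d}\,q^{dA}
 -\frac1{24}\sum_A k_A\log(1-q^A),
\end{equation}
with $\sigma(d)$ the sum of the divisors of $d$. Here $n_A$ is meant to count elliptic curves, and $k_A$ is meant to be the Chern number $2c_{n-3}-c_1c_{n-4}$ of the family of rational curves in class $A$.

For $n\leq5$ there are formulae for $k_A$ in terms of genus zero invariants. For $n\geq6$ embedded rational curves converge to multiple covers even in the best cases, and \cite{PZ} gives no definition of $k_A$. Pand\-ha\-ri\-pande and Zinger nevertheless expect contributions of the same form, and resulting integrality statements, in all dimensions \cite[\S0.5]{PZ}. The part of this expectation which does not depend on a definition of $k_A$ is the following.

\begin{conjecture}[Integrality in genus one; implicit in {\cite[\S0.5]{PZ}}]\label{Conj}
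For every closed symplectic Calabi--Yau manifold there are integers $n_A$ and $k_A$ for which \eqref{Eq_PZ} holds.
\end{conjecture}

Define $e_A\in\Q$ by
\begin{equation}\label{Eq_e}
 \GW_A=\sum_{dA'=A}\frac{\sigma(d)}{d}\,e_{A'} .
\end{equation}
Sums of this kind run over all pairs $(d,A')$ with $d\geq1$ and $dA'=A$. Since $\sum_d\frac{\sigma(d)}dq^d=-\sum_m\log(1-q^m)$, M\"obius inversion shows that Conjecture~\ref{Conj} is equivalent to $24e_A\in\Z$ for all $A$.

\begin{remark}
For $n=3$ the conjecture follows from \cite{IP}. For projective fourfolds, Gopakumar--Vafa integrality was recently obtained by Karpov and Thimm \cite[\S9.2]{KT}, following Pardon's work on threefolds \cite{Par}. For complete intersections of dimension at most five it was checked up to degree $100$ by Popa \cite{Pop}. For $n\geq6$ we know of no general result beyond the bound $24\operatorname{div}(A)\,\GW_A\in\Z$, which follows from the construction of Ruan and Tian \cite{RT}. Here $\operatorname{div}(A)$ is the divisibility of $A$ modulo torsion.
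\end{remark}

Our main result holds in all dimensions and does not require $X$ to be algebraic.

\begin{theorem}\label{Thm_Main}
Conjecture~\ref{Conj} is true. Equivalently, $24e_A\in\Z$ for every $A$, and
\[
 \exp\Big(24\sum_A\GW_A\,q^A\Big)=\prod_A\prod_{m=1}^\infty(1-q^{mA})^{-24e_A}
\]
is a series with integer coefficients.
\end{theorem}

Theorem~\ref{Thm_Local} is a local version. It applies separately to each open and closed subset of the space of pseudo-holomorphic cycles.

\begin{remark}
A factor $12$ is needed already for lines on the quintic threefold, where $\GW_A=2875/12$. Lines in the non-compact fivefold $\mathcal O_{\mathbb P^2}(-1)^{\oplus3}$ contribute $-1/8$ by \cite{PZ}. This suggests that $24$ is optimal.
\end{remark}

\begin{question}
We do not construct $k_A$ from genus zero invariants. In particular, for $n=4,5$ the conjectures of \cite{KP,PZ} also prescribe the residue of $24e_A$ modulo $24$, and this is not proved here. Is there a formula for this residue in terms of primary genus zero invariants in every dimension?
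\end{question}

The direct approach to Theorem~\ref{Thm_Main} is to choose a generic almost complex structure and add up local contributions. The difficulty lies with the spheres. They move in families of real dimension $2n-6$, break into trees, and converge to multiple covers. Each of the resulting strata contributes, and their complexity grows with $n$. An inhomogeneous perturbation as in \cite{RT} removes all of them at once. However, it needs a marked point. It therefore destroys the translation symmetry of the torus, which is the source of the series $\sum\sigma(d)q^d/d$.

Like Doan, Ionel, and Walpuski \cite{DIW}, we remember only the \emph{cycle} underlying a pseudo-holomorphic map, and for the local version we follow them in carrying out the cluster formalism of \cite{IP} in the space of cycles. In their work, passing to cycles forgets the genus. Here it forgets bubble trees and marked points. The graph of a map $u\colon E\to X$ is a cycle in $E\times X$. Its periods behave continuously when bubbles form or $E$ degenerates, and they are equivariant under translations. We use these periods as the coefficients of an inhomogeneous term.

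The resulting equation is non-local, but it is invariant under translations. For generic coefficients it has neither bubbles nor nodal solutions. Thus a cluster of any complexity can be deformed into finitely many isolated smooth tori. We let the domain vary in a pencil of plane cubics, so that translations are the only symmetries. The pencil has degree $24$ over the stack $\overline{\mathcal M}_{1,1}$, and this is the source of the denominator. What remains is a computation with signs.

Several other ingredients are borrowed. The principle that the perturbation may depend on the cycle being counted is due to Pardon \cite{Par}. Weighting orbits by their stabilisers goes back to Fuller \cite{Ful}. The dependence of the signs of covers of a torus on real characters was found by Taubes \cite{Tau}. Since the genus is fixed, Gromov's theorem takes the place of the geometric measure theory in \cite{DIW}.

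Section~\ref{Sec_Cycles} introduces the perturbed equation and proves compactness and transversality. Section~\ref{Sec_Proof} develops the cluster formalism and proves Theorem~\ref{Thm_Main}.

\section{The space of graph cycles}\label{Sec_Cycles}

The standing assumptions of this section are as follows.

\begin{situation}\label{Sit}
$(X,\omega)$ is a closed symplectic Calabi--Yau $2n$--manifold, and $H\subset X$ is a closed oriented submanifold of codimension two. $J$ is an $\omega$--compatible almost complex structure with two properties.
\begin{enumerate}
\item The union $S\subset X$ of all non-constant $J$--holomorphic spheres is covered by countably many smooth maps from manifolds of dimension at most $2n-4$.
\item The set $S_2\subset X\times X$ of pairs of distinct points joined by a chain of such spheres is covered by countably many smooth maps from manifolds of dimension at most $2n-2$.
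\end{enumerate}
\end{situation}

A generic $J$ has these properties, because simple stable maps of genus zero form manifolds of the expected dimension \cite[Theorem 6.2.6]{MS}.

\subsection{Definitions and results}

We first fix a threshold below which cylinders carry no topology.

\begin{lemma}\label{Lem_Neck}
There is a constant $c\in(0,1)$, smaller than the area of every non-constant $J$--holomorphic sphere, with the following property. Let $a\in(0,1]$. Let $u$ be an $a\Z$--periodic $J$--holomorphic map on $\{s_--2\leq\operatorname{Im}z\leq s_++2\}$ whose area on each disc of radius $2$ is at most $c$. Then on $\{s_-+R\leq\operatorname{Im}z\leq s_+-R\}$ the energy per period and the diameter of the image are at most $Ce^{-R/C}$, with $C=C(a)$.
\end{lemma}

\begin{proof}
The mean value inequality gives $|du|^2\leq C_0c$, with $C_0$ independent of $a$. If $c$ is small, the horizontal loops are short enough for the isoperimetric inequality. The energy of a subcylinder is the difference of the local actions of its boundary loops. Exponential decay follows as in \cite[Lemma 4.7.3]{MS}.
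\end{proof}

\begin{definition}
A \textbf{family} $\cE\to B$ is a holomorphic family of stable one-pointed curves of genus one over a compact Riemann surface. The base may be disconnected, and the $j$--invariant must be non-constant on each component. The \textbf{degree} is $\deg\cE:=2\deg j$. This is the degree of $B\to\overline{\mathcal M}_{1,1}$ as a map of stacks.

Let $B^\circ\subset B$ be the locus of smooth fibres. The other points are \textbf{cusps}. Write the smooth locus of the fibre over $b$ as $E_b=V_b/\Lambda_b$, with the marked point at the origin. Near each cusp the line bundle $V$ is trivialised so that $\Lambda_b=a\Z+a\tau(b)\Z$ for a constant $a\in(0,1]$. Here $\operatorname{Im}\tau(b)\to\infty$, and $\Lambda_b=a\Z$ at the cusp itself. A family comes with a Hermitian metric on $V$ which is standard in these trivialisations, and for which every $\Lambda_b$ contains a non-zero vector of length at most $1$.
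\end{definition}

\begin{definition}
A \textbf{graph cycle} over $b\in B$ is a triple $\bu=(u,\mu,\lambda)$ of the following kind.
\begin{enumerate}
\item $u\colon V_b\to X$ is smooth and $\Lambda_b$--periodic, with finite energy on $E_b$.
\item $\mu=u^*\omega+\sum_im_i\delta_{z_i}$ is a $\Lambda_b$--periodic signed measure with finitely many \textbf{atoms} $z_i$ in $E_b$. The masses $m_i$ are positive elements of $\omega(H_2(X,\Z))$, and $u(z_i)\in S$.
\item $\lambda$ is either zero or the counting measure of $\Lambda_b$. In the second case $\bu$ is \textbf{marked}, and we require that $u(0)\in H$ or that $0$ is an atom.
\end{enumerate}
For $z\in V_b$ let $\bu_z=(u_z,\mu_z,\lambda_z)$ be the pull-back of $\bu$ under $w\mapsto z+w$.

A \textbf{test form} is a triple $\alpha=(g,\psi,\psi')$ with $g\in C_c^\infty(\C\times X)$ and $\psi,\psi'\in C_c^\infty(\C)$. Given an isometry $V_b\cong\C$, the \textbf{period} of $\bu$ is
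\[
 \bu(\alpha):=\int_\C g(w,u(w))\,d\mathrm{Area}(w)+\mu(\psi)+\lambda(\psi').
\]
\end{definition}

One should picture the cycle in $V_b\times X$ formed by the graph of $u$ and vertical bubble trees over the atoms. The first two terms are its integral against the $2$--form $g\,d\mathrm{Area}+\psi\,\omega$. These forms detect the position and area of a bubble tree, and nothing else about it. The periods determine $(u,\mu,\lambda)$.

Fix a radial function $\theta\colon\C\to[0,1]$ which is smooth, equals $1$ on the disc of radius $2$, and is supported in the disc of radius $3$. The \textbf{active set} of $\bu$ is the open set
\[
 U(\bu):=\{z:\max(\mu_z(\theta),\lambda_z(\theta))>c\}.
\]

\begin{definition}
An \textbf{elementary term} is an expression
\[
 Y(b,\bu,x)=\chi(b)\,F\big(\mu(\theta),\lambda(\theta),\bu(\alpha_1),\dots,\bu(\alpha_N)\big)\,\xi(x)\otimes d\bar z .
\]
Here $\chi\in C^\infty(B)$ is supported where $V$ has been given a unitary trivialisation, the standard one near the cusps. The $\alpha_i$ are test forms and $\xi$ is a vector field on $X$. The function $F$ is smooth with bounded derivatives, and vanishes if its first two arguments are both at most $c$. The term is \textbf{invariant} if it does not involve $\lambda$.

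Choose a sequence $(Y_j)$ of elementary terms which approximates every elementary term, ingredient by ingredient, and whose invariant members approximate every invariant term. Following Floer \cite{Flo}, let $\cY$ be the separable Banach space of series $\sum y_jY_j$ with $\sum|y_j|w_j<\infty$. The weights $w_j$ are chosen so large that these series converge with all derivatives, uniformly on sets of bounded energy. They may be increased whenever convenient.

A \textbf{perturbation} is a pair $P=(\nu,Y)$ with $Y\in\cY$ and $\nu$ an inhomogeneous term in the sense of \cite{RT}, supported within distance $1$ of the origin. That is, $\nu(b,z,x)$ is an antilinear map $V_b\to T_xX$ depending smoothly on $(b,z,x)$. The perturbation is \textbf{invariant} if $\nu=0$ and $Y$ is a series of invariant terms.
\end{definition}

All perturbations below are taken from a small convex neighbourhood of zero. The equation to be studied is
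\begin{equation}\label{Eq_CR}
 \bar\partial_Ju(z)=\nu(b,z,u(z))+Y(b,\bu_z,u(z)),
\end{equation}
where $\nu$ is omitted if $\bu$ is unmarked. The right-hand side vanishes outside $U(\bu)$. Translates of unmarked solutions are again solutions.

Over a cusp, $U(\bu)$ is relatively compact in the cylinder $E_b$. Hence a map satisfying \eqref{Eq_CR} extends to the sphere, with values $u(\pm\infty)$ at the two ends.

\begin{definition}
A \textbf{component} is a graph cycle which satisfies \eqref{Eq_CR} and is either marked or has $\mu\neq0$. A \textbf{solution} is a component over $B^\circ$ without atoms. Its \textbf{class} is $u_*[E_b]$. A \textbf{degenerate solution} is one of the following:
\begin{enumerate}
\item a component over $B^\circ$ with at least one atom;
\item a cyclic chain of components $\bu^i$ over a cusp, with $u^i(+\infty)=u^{i+1}(-\infty)$, in which at most one component is marked and not all $\mu^i$ vanish.
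\end{enumerate}
A degenerate solution is \textbf{marked} if it contains a marked component.
\end{definition}

For $A\in H_2(X,\Z)$ let $\cZ_A(J)$ be the set of currents $v_*[\Sigma]$ of stable $J$--holomorphic maps $v\colon\Sigma\to X$ of genus one and class $A$. It is compact in the weak topology, by Gromov's theorem.

\begin{prop}[Compactness]\label{Prop_Compact}
Let $\omega(A)>0$ and $P_i\to P$. Let $(b_i,u_i)$ be solutions of class $A$ for $P_i$. Assume that all are marked, or that all are unmarked and the $P_i$ are invariant.
\begin{enumerate}
\item Either a subsequence converges smoothly to a solution for $P$, after translations in the unmarked case, or $P$ has a degenerate solution. The latter is marked if and only if the $u_i$ are.
\item If $P=0$, then a subsequence of the currents $(u_i)_*[E_{b_i}]$ converges to an element of $\cZ_A(J)$.
\end{enumerate}
\end{prop}

Fix $p>2$. At a solution, the linearisation of \eqref{Eq_CR} in $(b,u)$ is an operator
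\[
 \bD\colon T_bB\oplus W^{1,p}(E_b,u^*TX)\to L^p(E_b,\Lambda^{0,1}\otimes u^*TX).
\]
Here nearby tori are identified by real linear maps. The derivative of the periods takes values in smooth functions of $z$, so it is a compact operator. Hence $\bD$ is a compact perturbation of a complex linear Cauchy--Riemann operator. It has index $2$, and its determinant line has a canonical orientation. An unmarked solution is \textbf{non-degenerate} if $\bD$ is surjective. A marked solution is \textbf{regular} if $\bD$, together with the linearisation of the constraint $u(0)\in H$, is invertible.

\begin{prop}[Absence of Degenerations]\label{Prop_Generic}
\leavevmode
\begin{enumerate}
\item A generic invariant perturbation has no unmarked degenerate solutions.
\item For generic $\nu$, the perturbation $(\nu,0)$ has no marked degenerate solutions, and its marked solutions are regular.
\item Let $(P_t)_{t\in[0,1]}$ be a line segment of perturbations, and let $Z\in\cY$ be small and generic. For $t\in(0,1)$ the perturbation $P_t+(0,t(1-t)Z)$ has no marked degenerate solutions. Its marked solutions, for all such $t$ together, form a transversely cut out $1$--manifold.
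\end{enumerate}
\end{prop}

\begin{prop}[Non-degeneracy]\label{Prop_Rigid}
For a generic invariant perturbation every unmarked solution is non-degenerate, including those which factor through an isogeny.
\end{prop}

The proofs occupy the rest of this section. Section~\ref{Sec_Proof} uses only these three statements.

\subsection{Convergence of graph cycles}

\begin{proof}[Proof of Proposition~\ref{Prop_Compact}]
\emph{The energy is bounded.} Let $u$ be a solution of class $A$ with energy $\mathsf E$. The total variation of $u^*\omega$ is at most $\mathsf E$. By Fubini's theorem, the active set has area at most $\|\theta\|_{L^1}(\mathsf E+1)/c$ in $E_b$. The energy identity gives
\[
 \mathsf E\leq\omega(A)+C\,(\sup|\nu|+\sup|Y|)^2\,(\mathsf E+1).
\]
Since the perturbations are small, $\mathsf E$ is bounded.

\emph{Local limits.} Pass to a subsequence with $b_i\to b$, and recentre $u_i$ at any sequence of points. Regard the right-hand side of \eqref{Eq_CR} as a function of $(z,x)$. It is bounded in every $C^k$ on compact sets, because derivatives in $z$ fall on the test forms. So a subsequence of these functions converges, and Gromov's theorem applies to the graphs of the $u_i$; see \cite{Gro} and \cite[Chapters 4, 5, 8]{MS}. A subsequence of $(u_i)$ converges smoothly to a map $u$ away from a discrete set of points. At these points trees of $J$--holomorphic spheres are attached, and no energy is lost.

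Consequently $u_i^*\omega$ converges weakly to $\mu=u^*\omega+\sum m_k\delta_{z_k}$, where $m_k$ is the area of the tree at $z_k$ and $u(z_k)\in S$. Therefore all periods converge, and the limit graph cycle satisfies \eqref{Eq_CR} for $P$. In the marked case, centred at the origin, either $0$ is an atom or $u(0)\in H$.

If $b\in B^\circ$, this proves (1): either there is an atom, or the convergence is smooth.

\emph{Limits at a cusp.} Suppose that $b$ is a cusp. The active set of $u_i$ is not empty, since otherwise Lemma~\ref{Lem_Neck} would make $u_i$ constant. Each active point is within distance $3$ of the marked point or has a definite amount of energy within distance $3$. After passing to a subsequence, the active set is therefore contained in a fixed number of bands of bounded width, whose mutual distances tend to infinity. Each band contains an active point.

Take the local limit at each band, centred at the origin for the band containing the marked point. Every unmarked limit has $\mu_z(\theta)\geq c$ for some $z$, so it is a component. Between consecutive bands $u_i$ is $J$--holomorphic and satisfies the hypothesis of Lemma~\ref{Lem_Neck}. Hence the end values of consecutive limits agree, and no energy is lost between them. The total mass of the measures $\mu$ is $\omega(A)>0$. So the limits form a degenerate solution.

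If $P=0$, the limit maps and their bubble trees form a nodal $J$--holomorphic map of genus one and class $A$. As no energy is lost, the currents converge to its current. This proves (2).
\end{proof}

\subsection{Transversality}

For a component $\bu$ over $b$, let $\Lambda(\bu)\supset\Lambda_b$ be the group of all translations preserving $\bu$. Set $\Sigma(\bu):=V_b/\Lambda(\bu)$.

\begin{lemma}\label{Lem_Separate}
Let $\bu^1,\dots,\bu^\ell$ be components over the same point $b$. Assume that at most one is marked and that no two are translates of each other. Then each $\Lambda(\bu^i)/\Lambda_b$ is finite, and each active set $U^i\subset\Sigma(\bu^i)$ is non-empty. The functions
\[
 (i,z)\mapsto F\big(\mu^i_z(\theta),\lambda^i_z(\theta),\bu^i_z(\alpha_1),\dots,\bu^i_z(\alpha_N)\big),
\]
with $F$ as in an elementary term, are dense in $C_0(\coprod_iU^i)$. If no component is marked, those not involving $\lambda$ suffice.
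\end{lemma}

\begin{proof}
A marked component has $\Lambda(\bu)=\Lambda_b$ and is active at the origin. Let $\bu$ be unmarked. If the closed group $\Lambda(\bu)$ contained a line, there would be no atoms and $u^*\omega$ would vanish, contradicting $\mu\neq0$. Over a cusp, the finite non-zero measure $\mu$ has only real periods. In either case $\Lambda(\bu)/\Lambda_b$ is a discrete subgroup of a compact group.

If $U(\bu)$ were empty, $u$ would be $J$--holomorphic and $\mu$ would be non-negative. The choice of $c$ would exclude atoms, and Lemma~\ref{Lem_Neck} would make $u$ constant. Again $\mu$ would vanish.

The map $(i,z)\mapsto\bu^i_z$ is injective on $\coprod\Sigma(\bu^i)$, and periods determine a graph cycle. So the functions in question form a subalgebra of $C_0(\coprod U^i)$ which separates points and vanishes nowhere. The Stone--Weierstrass theorem applies.
\end{proof}

Over a cusp we compactify $\Sigma(\bu)$ to a sphere. The right-hand side of \eqref{Eq_CR} is supported in a fixed compact part of the cylinder for all maps $W^{1,p}$--close to $u$. Thus \eqref{Eq_CR} is a smooth Fredholm equation on $\Sigma(\bu)$. Since $c_1=0$, its index in $u$ is $0$ on a torus and $2n$ on a sphere.

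\begin{lemma}\label{Lem_Onto}
In the situation of Lemma~\ref{Lem_Separate}, choose finitely many distinct points $p_k\in\coprod\Sigma(\bu^i)$. Linearise the equations \eqref{Eq_CR} on the $\Sigma(\bu^i)$, together with the evaluation maps at the $p_k$, with respect to the maps $u^i$ and to $Y$. This linearisation is surjective. If no component is marked, invariant variations of $Y$ suffice.
\end{lemma}

\begin{proof}
The image is closed. Suppose that it is annihilated by sections $\eta^i\in L^{p'}$ and covectors $l_k$ at the points $u(p_k)$. Varying $Y$ and using Lemma~\ref{Lem_Separate} shows that $\eta^i=0$ on $U^i$.

The linearisation in $u^i$ has the form $D^i-N^i$. Here $D^i$ is a real linear Cauchy--Riemann operator, and $N^i$ comes from differentiating the periods. The sections in the image of $N^i$ vanish outside $U^i$, so they pair to zero with $\eta^i$. Therefore $(D^i)^*\eta^i=0$ away from the points $p_k$. Since $U^i$ is open and non-empty, unique continuation gives $\eta^i=0$. It follows that $l_k=0$ as well.
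\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Generic}]
Given a degenerate solution, regard each component as defined on $\Sigma(\bu)$. Suppose that two unmarked components of a chain are translates of each other. They have the same end values, so we may delete one of them together with everything between them. We do this on the side which does not contain the marked component. After finitely many steps Lemma~\ref{Lem_Separate} applies to the chain.

There are countably many choices for the groups $\Lambda(\bu)$, the homology classes, the masses of the atoms, and the manifolds covering $S$. Fix these. The unknowns are then the maps, the positions of the atoms, the points of the manifolds covering $S$, and $b$ if $b\in B^\circ$. By Lemma~\ref{Lem_Onto} and the Sard--Smale theorem, for generic $Y$ the solutions form a manifold whose dimension is the index. In the situation of (3) the dimension is larger by one.

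An atom away from the marked point changes the index by at most $2-4=-2$. The marked point changes it by $-2$ if it is not an atom, and by at most $-4$ if it is. In a chain, each sphere contributes $2n$ and each matching condition $-2n$. This gives the following table.
\[
\begin{array}{l|c|c}
 &\text{index}&\text{dimension of the orbits of translations}\\\hline
 \text{unmarked torus with an atom}&\leq0&2\\
 \text{unmarked chain}&\leq0&\geq2\\
 \text{marked torus with an atom}&\leq-2&0\\
 \text{marked chain}&\leq-2&\geq0
\end{array}
\]
The orbits are immersed because the stabilisers are finite. A manifold of dimension at most $0$ cannot contain an orbit of dimension $2$, which proves (1). The marked cases have negative dimension even in a one-parameter family. Marked solutions have index $0$. This proves (3).

For (2) we have $Y=0$, so $N^i=0$. Varying $\nu$ shows that $\eta$ vanishes near the origin of the marked component, and the proof of Lemma~\ref{Lem_Onto} applies to that component alone. This gives regularity and excludes marked tori with atoms. In a marked chain the other components are $J$--holomorphic spheres, possibly constant. So the pair of end values of the marked component lies in the diagonal or in $S_2$. These sets have codimension at least $2n$ in $X\times X$, whereas marked components over a cusp move in dimension at most $2n-2$. Hence there are no marked chains.
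\end{proof}

\subsection{Solutions which factor through isogenies}\label{Sec_Isogeny}

Let $u$ be an unmarked solution for an invariant perturbation. Its stabiliser is the finite abelian group $\Gamma_u:=\Lambda(\bu)/\Lambda_b\subset E_b$. The operator $\bD$ commutes with $\Gamma=\Gamma_u$, which acts trivially on $T_bB$. Therefore
\begin{equation}\label{Eq_Split}
 \bD=\bD^\Gamma\oplus\bigoplus_{\rho\neq1}D_\rho ,
\end{equation}
where $\rho$ runs over the non-trivial irreducible real representations of $\Gamma$. The summand $\bD^\Gamma$ is the linearisation on $\Sigma(\bu)$. Each $D_\rho$ is a compact perturbation of a Cauchy--Riemann operator on a bundle of degree zero over the torus $\Sigma(\bu)$, so it has index zero.

\begin{proof}[Proof of Proposition~\ref{Prop_Rigid}]
By Lemma~\ref{Lem_Onto} and the Sard--Smale theorem, $\bD^\Gamma$ is surjective for generic $Y$. It remains to show that each $D_\rho$ is injective.

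Fix $\Gamma$ and $\rho$, locally in $b$. Consider triples $(b,u,\kappa)$ in which $u$ is a solution with stabiliser $\Gamma$, and $\kappa\neq0$ is a $\rho$--isotypic section with $D_\rho\kappa=0$. This is a Fredholm problem of index $2$. Translations and scaling of $\kappa$ act on its solutions with orbits of dimension $3$. So it has no solutions for generic $Y$, provided that its linearisation in $(b,u,\kappa,Y)$ is surjective. Suppose that $(\eta_1,\eta_2)$ annihilates the image, with $\eta_1$ invariant and $\eta_2$ isotypic of type $\rho$.

Let $R_\rho$ be the space of $\rho$--isotypic real functions on $\Gamma$. Under convolution it is a field, isomorphic to $\R$ or $\C$, and its elements have sum zero. For a test form $\alpha=(g,0,0)$ let $\kappa_z(\alpha)$ be the derivative of $\bu_z(\alpha)$ in the direction $\kappa$. For $r\in R_\rho$, a linear combination $\alpha_r$ of translates of $\alpha$ satisfies
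\[
 \bu_z(\alpha_r)=\sum_{\gamma\in\Gamma}r(\gamma)\,\bu_{z+\gamma}(\alpha)=0
 \qquad\text{and}\qquad
 \kappa_z(\alpha_r)=\sum_{\gamma\in\Gamma}r(\gamma)\,\kappa_{z+\gamma}(\alpha).
\]
Vary $Y$ by an invariant elementary term which, near the translates of $\bu$, equals $h\cdot\bu(\alpha_r)\,\xi\otimes d\bar z$. Here $h$ is one of the functions in Lemma~\ref{Lem_Separate}. This term vanishes at every $\bu_z$, so it does not affect the equation for $u$. It changes $D_\rho\kappa$ by $-h\,\kappa_z(\alpha_r)\,\xi(u)\otimes d\bar z$. By Lemma~\ref{Lem_Separate}, for almost every active point $z$,
\[
 \sum_{\gamma\in\Gamma}\kappa_{z+\gamma}(\alpha_r)\,
 \big\langle\eta_2(z+\gamma),\xi(u(z))\otimes d\bar z\big\rangle=0 .
\]
By separability this holds for all $\alpha$, $r$, and $\xi$ simultaneously.

Since $\kappa\neq0$, there is an $\alpha$ for which $\gamma\mapsto\kappa_{z+\gamma}(\alpha)$ is a non-zero element of $R_\rho$. As $r$ varies, the first factor in the sum then runs through all of $R_\rho$. The second factor also lies in $R_\rho$, so it vanishes. Thus $\eta_2=0$ on the active set. Varying $\kappa$ and arguing as in Lemma~\ref{Lem_Onto} gives $\eta_2=0$ everywhere. Finally, that lemma gives $\eta_1=0$.
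\end{proof}

\section{The proof of integrality}\label{Sec_Proof}

In this section $(X,\omega)$ is a closed symplectic Calabi--Yau manifold and $A\in H_2(X,\Z)$ has $\omega(A)>0$. Choose a class in $H^2(X,\Z)$ which does not vanish on $A$, and represent it by a submanifold $H$. Then $H\cdot A'\neq0$ whenever $dA'=A$.

\subsection{Gromov--Witten invariants in genus one}

Calabi--Yau manifolds are semipositive, so the construction of Ruan and Tian \cite{RT} applies. Let $\cE$ be a family, and let $J$ and $\nu$ be generic. The marked solutions of class $A$ for $(\nu,0)$ are finite in number, and their signed count is
\begin{equation}\label{Eq_RT}
 \deg\cE\cdot(H\cdot A)\cdot\GW_A .
\end{equation}
This is the one-pointed invariant combined with the divisor axiom. A cobordism shows that the count does not depend on $J$, $\nu$, or the representative $H$.

The construction in \cite{RT} uses one particular family, but any other gives the same $\GW_A$. Indeed, two families pull back to the same family over the normalised and compactified curve of isomorphisms between their fibres. Under pull-back, both $\deg\cE$ and the count are multiplied by the degree of the covering, provided that no solution lies over a branch value. For projective $X$ these are the algebraic invariants \cite{LT}.

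\subsection{Cluster formalism}

The following is the notion of cluster from \cite{DIW}, without the requirement of a core.

\begin{definition}
Let $J$ be any $\omega$--compatible almost complex structure. An \textbf{$A$--cluster} is a weakly open set $\cU$ of $2$--dimensional currents on $X$ whose boundary does not meet $\cZ_A(J)$. For $d\geq1$ set $\cU/d:=\{T:dT\in\cU\}$.
\end{definition}

The set of all currents is a cluster. Every open and closed subset of $\cZ_A(J)$ is the intersection of $\cZ_A(J)$ with a cluster.

\begin{prop}[Cluster Stability]\label{Prop_Stable}
Let $\cU$ be an $A$--cluster.
\begin{enumerate}
\item $\cU$ is an $A$--cluster for all almost complex structures close to $J$.
\item If $J$ is as in Situation~\ref{Sit} and $P$ is sufficiently small, then no solution of class $A$ has its current in $\partial\cU$.
\item If $dA'=A$, then $\cU/d$ is an $A'$--cluster.
\end{enumerate}
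\end{prop}

\begin{proof}
Gromov's theorem implies (1), and Proposition~\ref{Prop_Compact} implies (2). For (3), note that a nodal curve of arithmetic genus one has a connected unramified cover of degree $d$, again of arithmetic genus one. Hence $d\cdot\cZ_{A'}(J)\subset\cZ_A(J)$.
\end{proof}

Define the \textbf{contribution} $\GW_A(\cU)$ by \eqref{Eq_RT}, using a generic almost complex structure near $J$ and a small generic $\nu$, and counting only solutions whose current lies in $\cU$. The cobordisms and coverings used above can be taken with small perturbations, so they do not cross $\partial\cU$. Thus $\GW_A(\cU)$ is independent of these choices and of $\cE$. Define $e_A(\cU)$ recursively by
\begin{equation}\label{Eq_eLocal}
 \GW_A(\cU)=\sum_{dA'=A}\frac{\sigma(d)}{d}\,e_{A'}(\cU/d).
\end{equation}

\begin{theorem}\label{Thm_Local}
For every $A$--cluster $\cU$ the number $24\,e_A(\cU)$ is an integer.
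\end{theorem}

Theorem~\ref{Thm_Main} is the case in which $\cU$ is the set of all currents. By Proposition~\ref{Prop_Stable}, we may and do assume from now on that $J$ is as in Situation~\ref{Sit}.

Let $u$ be a non-degenerate unmarked solution for an invariant perturbation. The kernel of $\bD$ is the tangent space to the orbit of translations, which is a copy of $V_b$. Set $\varepsilon(u)=+1$ if its complex orientation agrees with the canonical orientation of $\det\bD$, and $\varepsilon(u)=-1$ otherwise.

\begin{theorem}[Cluster Isotopy]\label{Thm_Isotopy}
Let $\cU$ be an $A$--cluster and let $\cE$ be a family. Let $(0,Y)$ be a sufficiently small invariant perturbation. Assume that it has no unmarked degenerate solutions, and that its unmarked solutions of class $A$ are non-degenerate. Then these form finitely many orbits $[u]$ under translations, and
\[
 \deg\cE\cdot\GW_A(\cU)=\sum_{[u]\,:\,u_*[E_b]\in\cU}\frac{\varepsilon(u)}{|\Gamma_u|}.
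\]
\end{theorem}

\subsection{Proof of the cluster isotopy theorem}

The set of orbits is compact by Proposition~\ref{Prop_Compact} and discrete by non-degeneracy. Hence it is finite. Move $H$ by an isotopy so that it is transverse to each of the maps $u$.

Since $Y$ does not involve $\lambda$, the marked solutions of class $A$ for $(0,Y)$ are the translates $u_z$ with $z\in E_b/\Gamma_u$ and $u(z)\in H$. They are regular. The sign of $u_z$ is $\varepsilon(u)$ times the sign of the intersection of $u$ with $H$ at $z$. So the orbit $[u]$ contributes
\begin{equation}\label{Eq_Orbit}
 \varepsilon(u)\,\frac{H\cdot A}{|\Gamma_u|}
\end{equation}
to the count of marked solutions.

The perturbation $(0,Y)$ has no marked degenerate solutions. To see this, forget the marking on such a solution. If the marked component has $\mu=0$, then it is $J$--holomorphic of area zero, hence constant, and can be deleted from the chain. In every case the result is an unmarked degenerate solution, contrary to the hypothesis.

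Choose a small generic $\nu$ as in Proposition~\ref{Prop_Generic}(2). Join $(\nu,0)$ to $(0,Y)$ by the path
\[
 P_t=\big((1-t)\nu,\;tY+t(1-t)Z\big),
\]
with $Z$ small and generic as in Proposition~\ref{Prop_Generic}(3). No $P_t$ has a marked degenerate solution. By Proposition~\ref{Prop_Compact}, the marked solutions of class $A$ along the path form a compact $1$--manifold with boundary. It is oriented by the canonical orientations of the determinant lines. By Proposition~\ref{Prop_Stable}, the solutions with current in $\cU$ form a union of its connected components. Therefore their signed counts at $t=0$ and $t=1$ agree. These are $\deg\cE\cdot(H\cdot A)\cdot\GW_A(\cU)$ and the sum of the numbers \eqref{Eq_Orbit}. \qed

\subsection{Contributions of non-degenerate tori}

Let $u$ be a non-degenerate unmarked solution for an invariant perturbation. For $\gamma\in\Gamma_u$, the map $u$ descends to the torus $E_b/\langle\gamma\rangle$. The linearisation there is the $\gamma$--invariant part of $\bD$, which is again surjective. Denote the corresponding sign by $\varepsilon_\gamma(u)$.

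\begin{prop}\label{Prop_Signs}
The number $\displaystyle\frac1{|\Gamma_u|}\sum_{\gamma\in\Gamma_u}\varepsilon_\gamma(u)$ is $0$ or $\pm1$.
\end{prop}

\begin{proof}
Each $D_\rho$ in \eqref{Eq_Split} is invertible. Let $s_\rho=\pm1$ be its sign with respect to the canonical orientation of $\det D_\rho$, and let $s$ be the sign of the problem on $E_b/\Gamma_u$. Canonical orientations are multiplicative under direct sums, so
\[
 \varepsilon_\gamma(u)=s\prod_{\rho\neq1,\ \rho(\gamma)=1}s_\rho .
\]

Suppose that $\dim\rho=2$. The action of $\Gamma_u$ gives the $\rho$--isotypic spaces a second complex structure $I$, which commutes with $J$ and with $D_\rho$. Deform $D_\rho$ linearly to the $\rho$--isotypic part of an invariant $J$--linear Cauchy--Riemann operator. This operator is the sum of its restrictions to the subspaces $I=J$ and $I=-J$. Each summand is a Cauchy--Riemann operator on a bundle of degree zero over a torus, so it has index zero. A term of finite rank which is linear for both $I$ and $J$ therefore makes it invertible.

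The whole deformation is $I$--linear. The orientation of the determinant lines given by $I$ is continuous, and assigns the sign $+1$ to every invertible operator. At the end of the deformation the canonical orientation also assigns the sign $+1$. So the two orientations agree, and $s_\rho=+1$.

Thus only one-dimensional representations can have $s_\rho=-1$. Let $\vartheta\colon\Gamma_u\to\{\pm1\}$ be the product of those which do. Such a $\rho$ contributes the factor $-\rho(\gamma)$ to $\varepsilon_\gamma(u)$. Hence $\varepsilon_\gamma(u)=\varepsilon(u)\,\vartheta(\gamma)$. The average of the character $\vartheta$ is $0$ or $1$.
\end{proof}

\subsection{Conclusion of the proof}

Let $\cE\to B=\mathbb P^1$ be a generic pencil of plane cubics, with one of its base points as the origin. It has twelve nodal fibres, each a simple pole of $j$. Hence $\deg\cE=24$.

Let $\varphi_2(d)$ be the number of elements of order $d$ in $(\Q/\Z)^2$. The pairs $(b,\gamma)$ with $b\in B^\circ$ and $\gamma\in E_b$ of order $d$ form an unramified covering $B_d^\circ\to B^\circ$ of degree $\varphi_2(d)$. Let $B_d$ be its compactification.

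\begin{lemma}\label{Lem_Hecke}
The tori $E_b/\langle\gamma\rangle$, with the metric pulled back from $V$, extend to a family $\cE_d\to B_d$ of degree $24\,\varphi_2(d)$.
\end{lemma}

\begin{proof}
Near a puncture the enlarged lattice is $a'\Z+a'\tau'\Z$. Here $a/a'$ is a positive integer, and $\tau'$ is an affine function of $\tau$ with positive rational slope. The monodromy is $\tau'\mapsto\tau'+m$ for a positive integer $m$. So the family extends by a nodal fibre, and the metric has the required form.

The degree of a family is a universal multiple of the integral of the pull-back of the hyperbolic area form under the period map. Locally the period maps of $\cE$ and $\cE_d$ differ by a M\"obius transformation of the upper half plane. So they induce the same area form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Local}]
There are finitely many pairs $(d,A')$ with $dA'=A$. An invariant elementary term for $\cE$ pulls back to one for $\cE_d$, given by the same formula on the plane $V_b$. We include these pull-backs among the terms defining the space $\cY$ of $\cE_d$. After increasing the weights for $\cE$, the pull-back is continuous for each of the relevant $d$.

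Choose an invariant perturbation $(0,Y)$ for $\cE$ as in Propositions~\ref{Prop_Generic}(1) and~\ref{Prop_Rigid}. Take it so small that, for each $(d,A')$, its pull-back is small enough for Theorem~\ref{Thm_Isotopy} with the family $\cE_d$ and the $A'$--cluster $\cU/d$.

An unmarked component for $\cE_d$ is an unmarked component for $\cE$ with additional periods. Therefore the pull-back has no unmarked degenerate solutions. Its unmarked solutions are non-degenerate, since their linearisations are invariant parts of surjective operators.

Consider the orbits of solutions for $\cE_d$ whose class $A'$ satisfies $dA'=A$ and whose current lies in $\cU/d$. They correspond bijectively to pairs $([u],\gamma)$, where $[u]$ is an orbit for $\cE$ of class $A$ with current in $\cU$, and $\gamma\in\Gamma_u$ has order $d$. Such a pair has sign $\varepsilon_\gamma(u)$ and stabiliser $\Gamma_u/\langle\gamma\rangle$. By Theorem~\ref{Thm_Isotopy} and Lemma~\ref{Lem_Hecke},
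\[
 24\,\varphi_2(d)\sum_{A'\,:\,dA'=A}\GW_{A'}(\cU/d)
 =\sum_{[u]}\ \sum_{\gamma\in\Gamma_u\text{ of order }d}\frac{d\,\varepsilon_\gamma(u)}{|\Gamma_u|}.
\]
Divide by $d$ and sum over $d$. Proposition~\ref{Prop_Signs} gives
\begin{equation}\label{Eq_Burnside}
 24\sum_{dA'=A}\frac{\varphi_2(d)}{d}\,\GW_{A'}(\cU/d)
 =\sum_{[u]}\frac1{|\Gamma_u|}\sum_{\gamma\in\Gamma_u}\varepsilon_\gamma(u)\ \in\ \Z .
\end{equation}

Since $\sum_{d\mid k}\varphi_2(d)=k^2$, we have
\[
 \sum_{d\mid m}\frac{\varphi_2(d)}{d}\cdot\frac{\sigma(m/d)}{m/d}
 =\frac1m\sum_{k\mid m}k^2\cdot\frac mk=\sigma(m).
\]
Substituting \eqref{Eq_eLocal} into \eqref{Eq_Burnside} therefore yields
\[
 24\sum_{mA'=A}\sigma(m)\,e_{A'}(\cU/m)\in\Z .
\]
The term with $m=1$ is $24\,e_A(\cU)$. In every other term $A'$ has smaller divisibility than $A$. The theorem follows by induction on the divisibility.
\end{proof}

\begin{remark}
A rational curve with normal bundle $\mathcal O(-1)^{\oplus2}$ in a threefold contributes $1/(12m)$ in degree $m$; see \cite[\S0.2]{PZ}. For the cluster around its $m$--th multiple, the left-hand side of \eqref{Eq_Burnside} equals $2m$.
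\end{remark}

\end{document}
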